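\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CZ}{CZ}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Shafarevich hyperbolicity and symplectic monodromy]{Shafarevich
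hyperbolicity and the symplectic monodromy of families of canonically
polarized manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A non-isotrivial family of canonically polarized manifolds over $\bP^1$
has at least three singular fibers. We show that it has at least three
fibers with non-trivial \emph{symplectic monodromy}. More generally,
over any curve, the orbifold defined by the orders of the local
symplectic monodromies is hyperbolic. There is no restriction on the
dimension of the fibers, on their Hodge numbers, or on the singularities
of the degenerate members. As a consequence, every family over a simply
connected manifold with rationally connected compactification is
isotrivial, even when that manifold is of log general type. The proof
counts pseudo-holomorphic sections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

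\subsection{Introduction}

Let $C$ be a smooth projective curve of genus $g$, let $S\subset C$ be
finite, and consider a smooth, non-isotrivial family of canonically
polarized manifolds over $C\setminus S$. Then $2g-2+\#S>0$. For families
of curves this is the hyperbolicity part of Shafarevich's conjecture
\cite{Sha63}. In higher dimensions it is due to Migliorini, Kov\'acs,
and Viehweg and Zuo \cite{Mig95,Kov96,Kov00,VZ01}. Viehweg conjectured
that the base of any family of maximal variation is of log general type
\cite{Vie01}. Kebekus and Kov\'acs proved this for surfaces and related
the moduli map to the minimal model program of the base
\cite{KK08,KK07}. Campana and P\u aun settled the general case
\cite{CP15}; see also \cite{PS17}.

These results count a degenerate fiber whether or not it is visible in
the topology of the family. In the two classical cases that distinction
does not arise. A degeneration of curves with trivial monodromy can be
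filled with a smooth curve, and a period map extends over a puncture
with trivial monodromy. In both cases hyperbolicity is therefore a
statement about monodromy. For canonically polarized manifolds neither
mechanism is available. The monodromy on cohomology can be trivial for a
non-isotrivial family, and a degeneration that has no smooth filling can
be trivial even as a symplectic fiber bundle, see
Examples~\ref{ex:burniat} and \ref{ex:pfaffian}. We show that
hyperbolicity is nevertheless a statement about monodromy, provided that
one uses the symplectic monodromy.

The use of pseudo-holomorphic sections in this circle of questions goes
back to Seidel \cite{Sei97} and to Lalonde, McDuff and Polterovich
\cite{LMP99,McD00}, whose work shows that smooth projective morphisms to
$\bP^1$ have sections. Pieloch \cite{Pie21} extended this to morphisms
with one singular fiber, and found unirulings when there are two, under
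a hypothesis on the first Chern class. In our setting the number of
singular fibers is arbitrary.

\subsection{Main results}

A canonically polarized manifold $F$ carries K\"ahler forms $\omega_F$
in the class $c_1(K_F)$. By Moser's theorem, a smooth family of such
manifolds over a connected base $U$ is a symplectic fiber bundle, and
its \emph{symplectic monodromy}
$$
\pi_1(U)\longrightarrow \pi_0\Symp(F,\omega_F)
$$
is well defined up to conjugation. Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $C$ be a smooth projective curve of genus $g$, let $S\subset C$ be
finite, and let $f^\circ:X^\circ\to C\setminus S$ be a smooth projective
family of canonically polarized manifolds. For $s\in S$, let
$m_s\in\bN\cup\{\infty\}$ be the order of the symplectic monodromy along
a small loop around $s$. If $f^\circ$ is not isotrivial, then
$$
2g-2+\sum_{s\in S}\Bigl(1-\frac1{m_s}\Bigr)>0 .
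$$
In particular, at least three local monodromies are non-trivial if
$g=0$, and at least one is non-trivial if $g=1$.
\end{thm}

For the next two statements, let $T$ be a projective manifold,
$D=\sum D_i$ a divisor with simple normal crossings, and $f^\circ$ a
smooth projective family of canonically polarized manifolds over
$T^\circ=T\setminus D$. Let $m_i$ be the order of the symplectic
monodromy around $D_i$, and set
$$
\Delta:=\sum\Bigl(1-\frac1{m_i}\Bigr)D_i\leq D .
$$

\begin{cor}\label{cor:psef}
If $K_T+\Delta$ is not pseudo-effective, then $\Var(f^\circ)<\dim T$. If
$\kappa(K_T+\Delta)=\dim T-1$, then the moduli map is constant on the
general fibers of the Iitaka fibration of $K_T+\Delta$.
\end{cor}

For surfaces these are the two fibration cases of \cite{KK07}, with $D$
replaced by the smaller boundary $\Delta$.

\begin{cor}\label{cor:sc}
If $T^\circ$ is simply connected and $T$ is rationally connected, then
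$f^\circ$ is isotrivial.
\end{cor}

For instance, the complement of a smooth curve of coprime bidegree
$(a,b)$ in $\bP^1\times\bP^1$ is simply connected, since its fundamental
group is abelian \cite{Nor83}. For $a,b\geq3$ it is of log general type,
so Viehweg's conjecture says nothing about it.

\begin{example}\label{ex:burniat}
Theorem~\ref{thm:main} is false for the monodromy on rational
cohomology. A Burniat surface with $K^2=6$ is a bidouble cover of the
sextic del Pezzo surface, and all its rational cohomology is pulled
back. Moving one branch curve in its pencil gives a non-isotrivial
family over an open subset of $\bP^1$ whose rational cohomology is
constant.
\end{example}

\begin{example}\label{ex:pfaffian}
Singular fibers with $m_s=1$ do occur. Let $A_0,A_1,A_2$ be skew
$5\times5$ matrices of quadrics on $\bP^8$, general subject to the
condition that $A_0$ vanishes at a point $o$. For $t\in\bC^2$ let $X_t$
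be the fivefold where $A_0+t_1A_1+t_2A_2$ has rank at most two. Its
canonical bundle is $\sO(1)$. Near $(o,0)$ the total space is the cone
over $\Gr(2,5)$, and the linear parts of $t_1,t_2$ span a general pencil
of hyperplanes. This pencil misses the dual variety of $\Gr(2,5)$, which
has codimension three. Hence $X_t$ is smooth for all small $t\neq0$,
while $X_0$ has one singular point, which is terminal. Restrict the
family to a line through $0$. Its symplectic monodromy around $0$ is
trivial, because a punctured ball in $\bC^2$ is simply connected. By
uniqueness of canonical models, no base change has a smooth canonically
polarized limit.
\end{example}

\begin{rem}
Two natural stronger statements are not proved here. One is that
$K_T+\Delta$ is big whenever the variation is maximal, which we obtain
only for $\dim T=1$. The other is that every non-isotrivial family has
infinite symplectic monodromy.
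\end{rem}

\subsection{Conventions and notation}

We work over $\bC$. Fibers are connected, of complex dimension
$n\geq1$. A \emph{Chern form} is a curvature form normalized to
represent $c_1$, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. We write
$B_a\subset\bC^n$ for the open ball of radius $a$.

\subsection{Outline of proof, outline of paper}

The count of sections of a smooth symplectic fibration over the sphere
is an invertible element of quantum homology. The central step,
Theorem~\ref{thm:invertible}, shows that this remains true in the
presence of an algebraic singular fiber. The usual proof reverses the
orientation of the base, which is impossible at a singular fiber. We use
instead a non-compact piece in which the fiber is cut down to a ball.
Sections cannot escape from that piece because of an estimate for
rotation numbers near a singular fiber, proved in
Section~\ref{sec:rotation}.

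It follows that a family over a disc has a holomorphic section with
controlled boundary behavior, as long as all singular fibers over the
disc have trivial monodromy. The index of that section is non-negative.
This bounds the area of the disc by a rotation number along its
boundary, Theorem~\ref{thm:iso}. In Part~\ref{part:proof} we apply the
bound to large discs in the universal cover of an elliptic curve or of
$\bC^*$ and reach a contradiction.

\part{TECHNIQUES}

\section{Symplectic fibrations and their sections}\label{sec:sections}

This section fixes terminology and collects the standard facts that we
use. Throughout, $(F,\omega_F)$ is a canonically polarized manifold with
$[\omega_F]=c_1(K_F)$.

\subsection{Fibrations}

\begin{defn}
A \emph{fibration} over a Riemann surface $\Sigma$, possibly with
boundary, is a proper map $p:Y\to\Sigma$ with a closed $2$-form $\Omega$
and an almost complex structure $J$ on $Y$, subject to the following
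conditions.
\begin{enumerate}
\item Over a neighborhood of a finite set $Z$ of interior points, $J$ is
integrable, $p$ is holomorphic and $\Omega$ is K\"ahler.
\item Over $\Sigma\setminus Z$ the map $p$ is a submersion, and $\Omega$
makes the fibers symplectomorphic to $F$. The structure $J$ preserves
the vertical bundle $T^v$, where it is compatible with $\Omega$. On the
\emph{horizontal} bundle, the $\Omega$-orthogonal complement of $T^v$,
it is the lift of the complex structure of $\Sigma$.
\end{enumerate}
\end{defn}

The restriction $R$ of $\Omega$ to the horizontal bundle is the
\emph{curvature}. We view it as a $2$-form on $\Sigma$ that depends on
the point in the fiber. A holomorphic section $u$ satisfies
\begin{equation}\label{eq:energy}
\int u^*\Omega=E(u)+\int R(u),
\end{equation}
where $E(u)\geq0$ is the energy of the vertical part of $du$. We call
$\int u^*\Omega$ the \emph{area} of $u$. The \emph{defect} of $Y$ is the
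integral over $\Sigma$ of the fiberwise maximum of $\max(0,-R)$. It
vanishes if $\Omega$ is K\"ahler. A \emph{perturbation} replaces
$\Omega$ by $\Omega+dH$, for a small $1$-form $H$ that vanishes on $T^v$
and near the singular fibers, and adjusts the horizontal part of $J$.

A fibration can be pulled back along any smooth map $\Sigma'\to\Sigma$
that is locally biholomorphic near the preimage of $Z$. One pulls back
$Y$, $\Omega$ and $J|_{T^v}$. Homotopies of such maps give deformations
of fibrations. We use this construction in three ways.
\begin{itemize}
\item Let $M$ be the part of $Y$ over an embedded circle in
$\Sigma\setminus Z$. Pulling back along a monotone map that collapses
$[0,r]\times S^1$ to this circle inserts a \emph{neck} $[0,r]\times M$
of curvature zero. The defect does not change. Whenever we glue along a
boundary, we first add short necks.
\item Collapsing a small disc to a point makes $Y$ a product over that
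disc. This defines the \emph{fiber sum} $Y\#Y'$.
\item If $W$ has no singular fibers, reversing the orientation of its
base gives a fibration $\overline W$.
\end{itemize}

Let $Y_0$ be a fibration over a disc, with boundary $M$. A \emph{smooth
filling} of $M$ is a fibration $W$ over a disc that has the same
boundary and no singular fibers. Write $\simeq$ for deformation
equivalence relative to the boundary, with $[\Omega]$ fixed. Then
\begin{equation}\label{eq:fold}
W\cup_M\overline W\simeq F\times S^2,\qquad
(Y_0\cup_M\overline W)\# W\simeq Y_0 .
\end{equation}
Indeed, $W\cup_M\overline W$ is pulled back from $W$ along a fold map,
which is null-homotopic. Likewise $\overline W\#W$ is pulled back from
$W$ along a fold map of an annulus, and this map is homotopic, relative
to the boundary, to the projection onto the boundary circle.

\begin{lem}\label{lem:filling}
Let $M$ be a symplectic $F$-bundle over a circle with trivial monodromy,
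and let $\Omega$ be a closed extension of the fiberwise forms that
represents $-c_1(T^v)$. Then $M$ has a smooth filling.
\end{lem}

\begin{proof}
Choose a symplectic trivialization $M=F\times S^1$. The class $c_1(T^v)$
is then pulled back from $F$, so $\Omega=\omega_F+d\alpha$. The form
$\alpha$ is closed on each fiber. Use $\omega_F+d(\chi\alpha)$ on the
product of $F$ and a disc, where $\chi$ is a radial cut-off function.
\end{proof}

\subsection{Rotation numbers}

A \emph{polarization} of a fibration is a connection with Chern form
$-\Omega$ on the circle bundle $(\det T^v\setminus0)/\bR_{>0}$ over the
union of the smooth fibers. Perturbations and pull-backs of a polarized
fibration are polarized.

An \emph{orbit} over a path in $\Sigma\setminus Z$ is a horizontal lift
$y$. Choose a unitary frame of $T^v$ along $y$. Linearized parallel
transport then becomes a path $\Psi$ in $\Sp(2n,\bR)$ starting at the
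identity. Let $\bar\mu(\Psi)$ be its mean index, normalized so that one
counterclockwise turn of $\bC$ has mean index $2$. Let $h\in\bR$ be the
number of turns that the determinant of the frame makes relative to a
parallel section for the polarization. The \emph{rotation number} of $y$
is
$$
\rho(y):=\bar\mu(\Psi)+2h .
$$

\begin{fact}[\cite{SZ92,BG92}]\label{fact:mean}
The mean index is a continuous, conjugation invariant, homogeneous
quasimorphism on the universal cover of $\Sp(2n,\bR)$. On unitary paths
it is twice the winding number of the determinant. It tends to zero if
the eigenvalues tend to $1$ uniformly along the path. If the end point
does not have the eigenvalue $1$, then the Conley--Zehnder index
satisfies $|\CZ-\bar\mu|\leq n$. \qed
\end{fact}

For a closed orbit we always use a periodic frame. Then $\rho(y)$ is
independent of the frame, and varies continuously with $y$ and with the
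fibration. For arbitrary orbits there is a constant $\kappa_n\geq1$,
depending only on $n$, such that up to an error of at most $\kappa_n$
the number $\rho$ is independent of the frame, is additive under
concatenation, and changes sign under reversal.

\subsection{Long necks}

Let $M$ lie over an oriented circle. After a perturbation we may assume
that all closed orbits of $M$ which cover the circle once are
non-degenerate. Let $\widehat Y$ be obtained from a polarized fibration
over a disc with boundary $M$ by attaching a half-infinite neck. Call
the end \emph{positive} if the circle is oriented as the boundary of the
disc, and \emph{negative} otherwise. If there are singular fibers,
assume that near them the polarization comes from a Hermitian
$\bQ$-line bundle $L$ with Chern form $\Omega$ and an identification
$K_{Y/\Sigma}=L+G$, where $G$ is an effective $\bQ$-divisor supported on
the singular fibers.

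\begin{fact}[{\cite[Ch.~4, 5, 8]{MS12}, \cite{Sal99,Sch95}}]
\label{fact:floer}
In this situation the following holds.
\begin{enumerate}
\item A sequence of holomorphic sections of bounded area, defined over
an exhausting sequence of domains, has a subsequence that converges over
compact sets, in Gromov's sense, to a section of finite energy with
trees of spheres attached in fibers. A section of finite energy is
asymptotic to a closed orbit of $M$.
\item After a generic perturbation supported over any given small disc,
all sections of finite energy are regular, and the evaluation maps at
distinct points are transverse to any given countable collection of
submanifolds.
\item At a section $u$ asymptotic to $y$, the space of sections then has
dimension
$$
n-2\int u^*\Omega-2\,u\cdot G\pm\bigl(\CZ(\Psi)+2h\bigr),
$$
where the sign is that of the end. \qed
\end{enumerate}
\end{fact}

The last item is the Riemann--Roch formula $n+2c_1\pm\CZ$, with the
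relative Chern number $c_1=-\int u^*\Omega-u\cdot G\pm h$ computed by
Chern--Weil theory. Since $u\cdot G\geq0$, Fact~\ref{fact:mean} gives
\begin{equation}\label{eq:dim}
\dim\ \leq\ 2n-2\int u^*\Omega\pm\rho(y).
\end{equation}

\subsection{Counting sections}

Let $\Lambda$ be the Novikov field of series $\sum a_\lambda q^\lambda$
over $\bQ$, and let $QH=H_*(F;\Lambda)$ be the quantum homology ring,
with unit $[F]$. Holomorphic spheres in $F$ have negative Chern number,
so quantum corrections raise the codimension. Consequently:
\begin{equation}\label{eq:local}
\text{$\mathfrak m:=H_{<2n}(F;\Lambda)$ is a nilpotent ideal, and
$\mathfrak m*\pt=0$.}
\end{equation}
In particular, every element outside $\mathfrak m$ is invertible.

Let $Y$ be a fibration over the sphere. Adding a large area form from
the base makes $\Omega$ symplectic. A \emph{stable section} is a stable
map of genus zero that has degree one over the base. It consists of a
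holomorphic section and trees of spheres in fibers. The \emph{Seidel
element} $e(Y)\in QH$ is defined as follows. The intersection number of
its $q^\lambda$-coefficient with $a\in H_*(F)$ is the Gromov--Witten
invariant that counts stable sections of area $\lambda$ through a cycle
representing $a$ in a smooth fiber.

\begin{fact}[\cite{FO99,Sei97,LMP99,McD00,LR01}]\label{fact:seidel}
These counts are invariant under deformation. They vanish if there are
no such stable sections, and they are the ordinary counts if all of them
are regular sections. One has $e(F\times S^2)=[F]$ and
$$
e(Y\#Y')=e(Y)*e(Y').\eqno\qed
$$
\end{fact}

\begin{rem}\label{rem:noncompact}
The product formula is the gluing formula along a \emph{smooth} fiber,
so singular fibers elsewhere play no role in it. Virtual classes, and
the cobordisms that prove invariance and gluing, are constructed from a
neighborhood of the curves involved. Fact~\ref{fact:seidel} therefore
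also applies to non-compact total spaces, and with an additional point
constraint, as long as all stable sections of the relevant areas stay in
a compact set throughout the deformation or gluing. We check this
condition whenever it is needed.
\end{rem}

\section{Rotation numbers near a singular fiber}\label{sec:rotation}

\begin{assumption}\label{ass:local}
Let $t:P\to\bD$ be a projective morphism from a complex manifold to a
disc, with smooth canonically polarized fibers over $\bD\setminus0$, and
with central fiber $\sum d_iE_i$ supported on a simple normal crossing
divisor. Let $L$ be a Hermitian $\bQ$-line bundle whose Chern form
$\omega$ is K\"ahler, with an identification
$$
K^{\log}:=K_{P/\bD}+\sum(1-d_i)E_i=L+\sum c_iE_i,\qquad c_i\in\bQ .
$$
\end{assumption}

Choose Hermitian metrics on the $\sO(E_i)$, with canonical sections
$s_i$, and a compactly supported function $\chi$ on $\bD$ that equals
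$1$ near $0$. For $0\leq\tau\leq1$ set
\begin{equation}\label{eq:omegatau}
\omega_\tau:=\omega+c\cdot dd^c\Bigl(\chi(t)\sum_i
\bigl(\|s_i\|^2+\tau\bigr)^{1/4}\Bigr).
\end{equation}
The function $x\mapsto(e^x+\tau)^{1/4}$ is convex, and its derivative is
bounded uniformly in $\tau$ when $x$ is bounded above. We can therefore
fix $c>0$ so small that $\omega_\tau\geq\frac12\omega$ for all $\tau$.
For $\tau>0$ the form $\omega_\tau$ is K\"ahler on $P$, and $\omega_0$
is K\"ahler away from the central fiber. Each $\omega_\tau$ is the Chern
form of a metric on $L$, which defines a polarization. Let
$M_\varepsilon=\{|t|=\varepsilon\}$, with the circle oriented
counterclockwise.

\begin{prop}\label{prop:rotation}
Fix $N\in\bN$ and $\eta>0$. If $\varepsilon$ is sufficiently small, and
$\tau$ is sufficiently small depending on $\varepsilon$, then the
following holds for $\omega_\tau$.
\begin{enumerate}
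\item\label{it:open} If all $c_i\geq0$, then every orbit $y$ in
$M_\varepsilon$ over $N$ counterclockwise turns satisfies
$\rho(y)\geq-2\kappa_n$.
\item\label{it:closed} If $y$ is a closed orbit over one turn, then there
is an index $i$ with $d_i=1$ and $|\rho(y)-2c_i|<\eta$.
\end{enumerate}
\end{prop}

The picture behind this is A'Campo's model of the monodromy
\cite{AC75}. The relation between indices and discrepancies is due to
McLean \cite{McL19}, see also \cite{FP24}. We give a direct proof for
the forms \eqref{eq:omegatau}.

\begin{proof}
Near a fixed $M_\varepsilon$ the forms $\omega_\tau$ converge smoothly
to $\omega_0$. By compactness of the space of orbits it suffices to
treat $\tau=0$, with strict inequalities. Consider a sequence of orbits
over $N$ turns, with $\varepsilon\to0$. We pass to subsequences freely,
and assume that the initial points converge to a point $p$ of the
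central fiber. We will find real numbers $x_i\geq0$ with $\sum d_ix_i=1$
such that, for suitable frames,
\begin{equation}\label{eq:limit}
\rho(y)\longrightarrow 2N\sum c_ix_i .
\end{equation}
For closed orbits over one turn, the frames will be periodic and the
$x_i$ will be integers. Both assertions follow from this.

\emph{The metric.} Choose coordinates $(z_1,\dots,z_k,w)$ at $p$ with
$t=\prod z_i^{d_i}$. Put $\zeta_i=\log z_i$ and
$r_i=\|s_i\|^{1/2}=|z_i|^{1/2}e^{\phi_i}$, where $\phi_i$ is smooth.
Near $p$ the form $\omega_0$ is the sum of a smooth K\"ahler form and of
the forms $c\,dd^cr_i$, $i\leq k$. We have
$$
\partial\bar\partial r_i=r_i\bigl((\tfrac14d\zeta_i+\partial\phi_i)\wedge
(\tfrac14d\bar\zeta_i+\bar\partial\phi_i)+\partial\bar\partial\phi_i\bigr),
\qquad dz_i=O(r_i^2)\,d\zeta_i .
$$
The Hermitian matrix $\mathsf G$ of $\omega_0$ in the coordinates
$(\zeta,w)$ therefore factors as
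\begin{equation}\label{eq:matrix}
\mathsf G=\mathsf R\,\mathsf H,\qquad
\mathsf R=\operatorname{diag}(r_1,\dots,r_k,1,\dots,1),\qquad
\mathsf H=\begin{pmatrix}b\cdot1&a(w)\\0&g(w)\end{pmatrix}+o(1).
\end{equation}
Here $b>0$ is a constant, $a$ and $g$ are smooth, and $g$ is positive
definite. The error term tends to zero with $z$, together with its
derivatives in $(\zeta,w)$.

\emph{The flow.} Let $\mathsf d=(d_1,\dots,d_k,0,\dots,0)$. The vertical
space is the constant subspace $V=\{\sum d_i\,d\zeta_i=0\}$. The
horizontal lift of $\partial/\partial\log t$ is
$v=\mathsf G^{-1}\mathsf d/(\mathsf d\cdot\mathsf G^{-1}\mathsf d)$. Set
$$
\xi_i:=\frac{d_i/r_i}{\sum_jd_j^2/r_j},\qquad
\xi:=(\xi_1,\dots,\xi_k,0,\dots,0).
$$
This vector is proportional to $\mathsf R^{-1}\mathsf d$ and satisfies
$\mathsf d\cdot\xi=1$. It is bounded together with its derivatives. By
\eqref{eq:matrix}, $v=\xi+o(1)$, again with derivatives. With
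$\theta=\arg t$ as time, orbits thus satisfy
$$
(\operatorname{Im}\zeta_i)'=\xi_i+o(1),\qquad
(\operatorname{Re}\zeta_i)'=o(1),\qquad w'=o(1).
$$
In particular the whole orbits converge to $p$. Up to $o(1)$, the vector
$\xi$ depends only on $(\operatorname{Re}\zeta,w)$. Hence $\xi_i$
converges uniformly along the orbits to a constant $x_i\geq0$, with
$\sum d_ix_i=1$. The total change of $\arg z_i$ converges to
$2\pi Nx_i$, so $x_i$ is an integer if the orbits are closed and $N=1$.
In the same way, the derivative of the vector field converges to a
constant matrix $\mathsf N$. This matrix takes values in the
$\operatorname{Im}\zeta$-directions and vanishes on them. So
$\mathsf N^2=0$, and the linearized flow is $1+\theta\mathsf N+o(1)$.

\emph{The frames.} Along the orbits,
$\mathsf R(\theta)^{-1}\mathsf R(0)\to1$, and $\mathsf H$ converges to a
constant invertible matrix. Thus
$\mathsf G(\theta)^{-1}\mathsf G(0)\to1$. Let $\mathsf G_V$ be the
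restriction of the Hermitian form to $V$. The operator
$\mathsf G_V(\theta)^{-1}\mathsf G_V(0)$ is the composite of
$\mathsf G(\theta)^{-1}\mathsf G(0)|_V$ with the projection to $V$ along
$v$. That projection is bounded, so the operator tends to $1$. Its
positive square root $\mathsf A(\theta)$ is an isometry
$(V,\mathsf G_V(0))\to(V,\mathsf G_V(\theta))$, and we use it as a
unitary frame. It is periodic if the orbit is closed. In this frame
$$
\Psi(\theta)=\mathsf A(\theta)^{-1}
\bigl(1+\theta\mathsf N+o(1)\bigr)\big|_V .
$$
The eigenvalues tend uniformly to $1$, so $\bar\mu(\Psi)\to0$.

Finally, $\det\mathsf A>0$. The determinant of the frame is therefore a
positive multiple of a constant element of $\det V$, that is, of a local
generator of $(K^{\log})^{-1}$. This generator equals
$\prod z_i^{c_i}\cdot\ell$ for a local generator $\ell$ of $L^{-1}$. In
the frame $\ell$, the connection form is a smooth form on $P$ plus
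multiples of the $\partial r_i$, and its integral over the orbits tends
to zero. Hence $h\to N\sum c_ix_i$, which proves \eqref{eq:limit}.
\end{proof}

\section{The Seidel element of a singular fiber}\label{sec:invertible}

\begin{thm}\label{thm:invertible}
Let $Y$ be a fibration over the sphere with a single singular fiber.
Assume that near this fiber $Y$ agrees with a degeneration $(P,\omega)$
as in Assumption~\ref{ass:local}. Then $e(Y)$ is invertible.
\end{thm}

The proof takes up this section. By deformation invariance, we may
replace $\omega$ by $\omega_\tau$ for any $\tau>0$. For small
$\varepsilon$ write $P_\varepsilon=\{|t|\leq\varepsilon\}$ and
$Y=P_\varepsilon\cup\overline W$, where $W$ is a smooth filling of
$M_\varepsilon$.

\subsection{Choice of a component}

By \eqref{eq:fold}, $e(W\cup\overline W)=[F]$. So there are sections of
bounded area however long the neck between the two halves is. By
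Fact~\ref{fact:floer}, every non-degenerate perturbation of
$M_\varepsilon$ has a closed orbit over one turn, and hence so does
$M_\varepsilon$. Proposition~\ref{prop:rotation}(\ref{it:closed}) shows
that the central fiber has a component of multiplicity one.

Among the components of multiplicity one, let $E_0$ be one for which
$c_i$ is minimal. Changing the identification in
Assumption~\ref{ass:local} by a rational power of $t$ replaces $c_i$ by
$c_i-c_0d_i$ and does not affect the forms. We may thus assume that
\begin{equation}\label{eq:normalize}
c_0=0,\qquad\text{and}\qquad c_i\geq0\ \text{ whenever }d_i=1 .
\end{equation}

Choose a point $x\in E_0$ that lies on no other component. Adding $dd^c$
of a function supported near $x$, we can arrange that $\omega$ is flat
near $x$. More precisely, we arrange that there are coordinates
$(w,t)\in B_3\times\{|t|<\varepsilon_0\}$ centered at $x$ in which
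$\omega$ is the sum of a constant multiple $\omega_B$ of the Euclidean
form in $w$ and of a form in $t$. Choose the metrics so that, in this
chart, $\|s_0\|=|t|$ and the other $\|s_i\|$ are constant. Then
$\omega_\tau=\omega_B+\beta$ in the chart, where $\beta$ is a form in
$t$. Its integral over $\{|t|\leq5\varepsilon\}$ tends to zero with
$\varepsilon$, uniformly in $\tau$.

\subsection{A non-compact end}

Extend $\beta$ from $\{|t|\leq5\varepsilon\}$ to $\bP^1$ in such a way
that $\int_{\bP^1}\beta=0$ and that $\int_{\bP^1}|\beta|$ still tends to
zero with $\varepsilon$. Equip $B_3\times\bP^1$ with $\omega_B+\beta$,
and glue it to $P$ by means of the chart to obtain
\begin{align*}
\mathcal E&:=\{\varepsilon\leq|t|<4\varepsilon\}\ \cup\
B_1\times\{\varepsilon\leq|t|\leq\infty\},\\
\mathcal E^+&:=\{\varepsilon\leq|t|<5\varepsilon\}\ \cup\
B_3\times\{\varepsilon\leq|t|\leq\infty\}.
\end{align*}
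Apart from being non-proper, these are fibrations over a disc with
boundary $M_\varepsilon$, and $\mathcal E$ is relatively compact in
$\mathcal E^+$. Since $c_0=0$ and $d_0=1$, the polarization extends
across $t=0$ in the chart. Since $\int\beta=0$, it extends from there to
$B_3\times\bP^1$. So $\mathcal E^+$ is polarized. We call a section
\emph{pinned} if it passes through the point $w=0$, $t=\infty$.

\begin{lem}\label{lem:small}
There is a number $\eta_0>0$, depending only on $\omega_B$, with the
following property. A pinned holomorphic section of $\mathcal E^+$ over
$\{|t|>2\varepsilon\}$ of energy at most $\eta_0$ lies in
$B_{2/3}\times\bP^1$ over $\{|t|\geq3\varepsilon\}$.
\end{lem}

\begin{proof}
Let $U$ be the open set over which the section lies in
$B_3\times\bP^1$. There it is the graph of a holomorphic map
$w:U\to B_3$ of area at most $\eta_0$. If $\eta_0$ is small, the
Cauchy--Schwarz inequality gives a circle $\gamma=\{|t|=s\}$, with
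$2\varepsilon<s<3\varepsilon$, such that $w(\gamma\cap U)$ has length
less than $1/20$. Let $A=\{|t|>s\}$. If $w$ is constant on a component
of $A\cap U$, then this component is all of $A$ and we are done.

Otherwise, note that $w|_{A\cap U}$ is proper over the complement of the
closure of $w(\gamma\cap U)$ in $B_3$. Lelong's lower bound for the area
of an analytic curve through the center of a ball shows, for small
$\eta_0$, that every point of $w(A\cap U)\cap B_1$ has distance less
than $1/4$ from $w(\gamma\cap U)$. Applying this to $w(\infty)=0$ gives
$\gamma\subset U$ and $w(\gamma)\subset B_{3/10}$. Applying it again
shows that $|w|$ omits the value $2/3$ on $A\cap U$. The claim follows
because $A$ is connected.
\end{proof}

Fix $\eta>0$ such that $3\eta$ is smaller than $\eta_0$, smaller than
$1$, and smaller than the $L$-degree of every curve in a fiber of $P$.
Then fix $\varepsilon$, and then $\tau$, sufficiently small. Attach a
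half-infinite neck to $\mathcal E^+$; this is a negative end. Choose a
small generic perturbation, supported over the neck and over
$\{|t|<2\varepsilon\}$, and translation invariant on the neck. We can
achieve the following.
\begin{enumerate}
\item[(a)] The closed orbits over one turn are non-degenerate and
satisfy $\rho(y)\geq-\eta$. This uses \eqref{eq:normalize} and
Proposition~\ref{prop:rotation}(\ref{it:closed}).
\item[(b)] The defect is at most $\eta$. This remains true if the
perturbation is cut off somewhere on the neck, or scaled by a factor in
$[0,1]$.
\item[(c)] The spaces of pinned sections of finite energy are cut out
transversally. Isolated pinned sections meet no rational curve in any
fiber over $\{|t|=4\varepsilon\}$.
\end{enumerate}
For the last point, recall that the fibers are not uniruled. Their
rational curves thus lie in countably many submanifolds of
$M_{4\varepsilon}$ of real codimension at least two, and a circle
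transverse to these is disjoint from them.

For any fibration $Y_0$ over a disc with boundary $M_\varepsilon$, let
$Q_r(Y_0)$ be obtained by gluing $Y_0$, a neck of length $r$, and
$\mathcal E$. The perturbation is cut off at the inner end of the neck.

\begin{prop}\label{prop:compact}
For every $\lambda>0$ there is a number $r(\lambda)$ with the following
property. If $Y_0$ has defect at most $\lambda$ and $r\geq r(\lambda)$,
then the pinned stable sections of $Q_r(Y_0)$ of area at most $\lambda$
stay at a distance from the frontier of $\mathcal E$ in $\mathcal E^+$
that is bounded below by a positive number depending only on $\lambda$.
\end{prop}

\begin{proof}
Otherwise there are such stable sections, with $r\to\infty$, that come
arbitrarily close to the frontier. By \eqref{eq:energy}, their areas
over $\mathcal E$ and the neck are bounded. A subsequence converges on
this part to a pinned section $u$ of $\mathcal E^+$, asymptotic to a
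closed orbit $y$, with spheres attached. The limit meets the frontier.

Pinning imposes $2n$ conditions. By \eqref{eq:dim} and (a), the
dimension $\delta$ of the space of pinned sections at $u$ satisfies
$$
0\leq\delta\leq-2\int u^*\Omega+\eta .
$$
By \eqref{eq:energy} and (b), we also have
$\int u^*\Omega\geq E(u)-\eta$. Hence $\delta\leq3\eta<1$ and
$E(u)\leq\frac32\eta$. So $u$ is isolated, and by Lemma~\ref{lem:small}
it does not meet the frontier, which lies over
$\{|t|\geq4\varepsilon\}$. By (c), no sphere is attached over
$\{|t|=4\varepsilon\}$. No sphere occurs over $\{|t|>4\varepsilon\}$,
where the fibers are balls. This is a contradiction.
\end{proof}

\subsection{End of the proof}

By Proposition~\ref{prop:compact} and Remark~\ref{rem:noncompact},
counting pinned stable sections of $Q_r(Y_0)$ defines an element
$e'(Y_0)\in QH$. Each coefficient is computed with $r$ sufficiently
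large. The bound in the proposition depends on $Y_0$ only through its
defect. The defect stays bounded in a compact deformation, and also when
the neck of a fiber sum is stretched. Thus $e'$ is deformation invariant
and satisfies the product formula. From \eqref{eq:fold} we get
$P_\varepsilon\simeq Y\#W$, and so
\begin{equation}\label{eq:product}
e'(P_\varepsilon)=e(Y)*e'(W).
\end{equation}

We claim that $e'(W)\in\Lambda\cdot\pt$. Fix an area bound. If $|t|$ is
slightly smaller than $4\varepsilon$, Proposition~\ref{prop:compact}
shows that the pinned stable sections meet the fiber over $t$ only
inside the ball $B_2$. Every homology class of positive codimension is
represented by a cycle that misses this ball. So $e'(W)$ pairs to zero
with all such classes, as claimed.

Next we claim that $e'(P_\varepsilon)\neq0$. Consider pinned stable
sections of area zero, and scale the perturbation down to zero. By (b)
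and \eqref{eq:energy}, the energy of the section plus the area of the
spheres is at most $\eta$ throughout. Hence there are no spheres, and
Lemma~\ref{lem:small} keeps the sections in a compact set. The
coefficient of $q^0$ can therefore be computed without perturbation. In
that case the whole of $B_1\times S^2$ is contained in
$Q_r(P_\varepsilon)$ as a product. The coordinate $w$ of a pinned
section is a proper holomorphic map from an open subset of $S^2$ to
$B_1$, which takes the value $0$ and has area less than $\eta_0$. By
Lelong's bound, the section is the constant section $w=0$. It is
regular, because its normal bundle is trivial. So the coefficient of
$q^0$ is $\pt$.

By \eqref{eq:product}, the two claims give $e(Y)*\pt\neq0$. By
\eqref{eq:local}, $e(Y)$ is not in $\mathfrak m$ and is therefore
invertible. This proves Theorem~\ref{thm:invertible}. \qed

\section{An isoperimetric inequality}\label{sec:iso}

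\begin{assumption}\label{ass:global}
Let $f:X\to C$ be a morphism from a projective manifold to a smooth
curve. Assume that the fibers over $C\setminus S$ are smooth and
canonically polarized, and that $f^{-1}(S)$ has simple normal crossing
support. Let $L$ be an ample $\bQ$-line bundle with $K_{X/C}=L+G$, where
$G$ is an effective $\bQ$-divisor supported over $S$.
\end{assumption}

A K\"ahler form $\omega\in c_1(L)$ makes $X$ a polarized fibration.

\begin{thm}\label{thm:iso}
Under Assumption~\ref{ass:global}, let $\beta$ be an area form on $C$
with $\omega\geq f^*\beta$. Let $\iota:\Sigma\to C$ be a holomorphic
immersion of a closed disc such that $\iota(\partial\Sigma)$ misses $S$,
and such that the symplectic monodromy is trivial around every point of
$S\cap\iota(\Sigma)$. Then there is a closed orbit $y$ over
$\partial\Sigma$ with
$$
\int_\Sigma\iota^*\beta\ \leq\ n+\tfrac12\rho(y).
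$$
\end{thm}

\begin{proof}
Let $X_\Sigma$ be the pull-back of $X$. Let $P_1,\dots,P_k$ be its
restrictions to small disjoint discs around the points of
$\iota^{-1}(S)$. By Lemma~\ref{lem:filling}, each $\partial P_j$ has a
smooth filling $W_j$. Put $Y_j=P_j\cup\overline W_j$. Replacing each
$P_j$ by $W_j$ turns $X_\Sigma$ into a smooth filling $W$ of
$\partial X_\Sigma$. By \eqref{eq:fold},
$$
Y:=X_\Sigma\cup\overline W\ \simeq\
(F\times S^2)\#Y_1\#\cdots\#Y_k .
$$
By Theorem~\ref{thm:invertible}, $e(Y)$ is a product of invertible
elements, and so it is not zero.

Insert a neck along $\partial X_\Sigma$, and perturb so that
Fact~\ref{fact:floer} applies. Since $e(Y)\neq0$, there are stable
sections of one fixed area for every length of the neck. In the limit we
obtain a section $u$ of $X_\Sigma$ with a positive end, asymptotic to a
closed orbit $y$. By \eqref{eq:dim},
$$
\int u^*\Omega\leq n+\tfrac12\rho(y).
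$$
The unperturbed curvature is at least $\iota^*\beta$. By
\eqref{eq:energy}, the left-hand side is at least $\int\iota^*\beta$, up
to an error that tends to zero with the perturbation. Let the
perturbation tend to zero and take a limit of the orbits.
\end{proof}

\part{PROOF OF THEOREM~\ref{thm:main}}\label{part:proof}

\section{Setup and notation}

Assume that $f^\circ$ is not isotrivial and that
$2g-2+\sum(1-1/m_s)\leq0$. We first reduce to one of two cases:
\begin{enumerate}
\item[(A)] $C$ is an elliptic curve and all $m_s=1$;
\item[(B)] $C=\bP^1$, the set $S$ contains $0$ and $\infty$, and $m_s=1$
for all other $s\in S$.
\end{enumerate}
If $g=1$, we are in case (A). If $g=0$ and at most two $m_s$ differ from
$1$, we are in case (B), after enlarging $S$. In all remaining cases,
the orbifold $(C,m_s)$ has a finite orbifold-\'etale cover by $\bP^1$,
by $\bC^*$ or by an elliptic curve. The pull-back of the family to this
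cover is not isotrivial and falls under (A) or (B).

In case (B), a further base change $t\mapsto t^k$ is \'etale over
$\bC^*$. By semistable reduction, we may therefore assume that $f^\circ$
has a smooth projective model whose fibers over $0$ and $\infty$ are
reduced with simple normal crossings.

Non-isotriviality is used only through the following positivity theorem.

\begin{fact}[\cite{Kol87,EV90}]\label{fact:ample}
Let $f:X\to C$ be a morphism from a projective manifold to a smooth
curve whose general fiber is connected and of general type. If $f$ is
not birationally isotrivial, then $f_*\omega_{X/C}^m$ is ample for all
sufficiently divisible $m>1$. \qed
\end{fact}

\begin{lem}\label{lem:model}
The family $f^\circ$ has a model that satisfies
Assumption~\ref{ass:global}. In case (B), it can be chosen so that all
the numbers $c_i$ of Assumption~\ref{ass:local} are non-negative for the
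fibers over $0$ and $\infty$.
\end{lem}

\begin{proof}
Start with a smooth projective model $X_1$, semistable over $0$ and
$\infty$ in case (B). By Fact~\ref{fact:ample}, for suitable $m$ the
system $|mK_{X_1/C}|$ has no base points on $X^\circ$ and embeds it in a
projective space. Let $X_2$ be the closure of the image. Blowing up
centers outside $X^\circ$, we obtain a manifold $X\to X_2$ that admits a
morphism $\pi:X\to X_1$ and whose fibers over $S$ have simple normal
crossing support. Let $H$ be the pull-back of the hyperplane class. Then
$m\,\pi^*K_{X_1/C}=H+G_1$, with $G_1$ effective and supported over $S$.
Since $X\to X_2$ is a composite of blow-ups, there is an effective
$\bQ$-divisor $G_2$, supported over $S$, such that
$L:=\frac1m(H-G_2)$ is ample.

Thus $\pi^*K_{X_1/C}-L$ is effective and supported over $S$. The same is
true for $K_{X/C}-\pi^*K_{X_1/C}$, because $X_1$ is smooth. Near a
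semistable fiber of $X_1$, the divisor $K^{\log}-\pi^*K_{X_1/C}$ is
effective as well, because $X_1$ together with that fiber is a log
canonical pair.
\end{proof}

Fix such a model, a K\"ahler form $\omega\in c_1(L)$, and an area form
$\beta$ on $C$ with $\frac12\omega\geq f^*\beta$. Put $a=\int_C\beta>0$.
Below, corners of domains are understood to be rounded off, at a bounded
cost in area and in rotation number.

\section{Proof in case (A)}

Let $\Pi$ be a fundamental parallelogram for the covering
$\iota:\bC\to C$ whose boundary misses the preimage of $S$. Let
$\Sigma_k$ be a block of $k\times k$ translates of $\Pi$. Then
$\int_{\Sigma_k}\iota^*\beta=ak^2+O(1)$.

The loop $\iota(\partial\Sigma_k)$ is a concatenation of $O(k)$ paths
taken from a finite list. The orbits over each of these paths form a
compact family, so their rotation numbers are bounded. Hence
$\rho(y)=O(k)$ for every closed orbit $y$ over $\partial\Sigma_k$. For
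large $k$, this contradicts Theorem~\ref{thm:iso}. \qed

\section{Proof in case (B)}

Here area and boundary length grow at the same rate, and we need the
one-sided estimate of Section~\ref{sec:rotation}. Choose $N$ such that
$Na>8\kappa_n$. Replace $\omega$ by the form \eqref{eq:omegatau} near
the fibers over $0$ and $\infty$, using the coordinates $t$ and $1/t$.
The new form is still at least $f^*\beta$. By Lemma~\ref{lem:model}, we
can choose $\varepsilon$ and $\tau>0$ so that
Proposition~\ref{prop:rotation}(\ref{it:open}) applies at both points,
for this $N$. We can also require that the annulus
$\{\varepsilon\leq|t|\leq1/\varepsilon\}$ has $\beta$-area at least
$a/2$.

Choose a ray $\{\arg t=\theta_0\}$ that misses $S\cap\bC^*$. Let
$\iota=\exp$, and consider the rectangles
$$
\Sigma_k=\{\,\log\varepsilon\leq\operatorname{Re}\zeta\leq-\log\varepsilon,
\quad\theta_0\leq\operatorname{Im}\zeta\leq\theta_0+2\pi Nk\,\}.
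$$
Then $\int_{\Sigma_k}\iota^*\beta\geq\frac12Nak-O(1)$.

The boundary of $\Sigma_k$ consists of two paths along the ray, which do
not depend on $k$, and of two circular paths. These make $Nk$ turns
around $0$ and around $\infty$, in both cases \emph{clockwise} with
respect to the local coordinate. Cut them into $2k$ pieces of $N$ turns
each. By Proposition~\ref{prop:rotation}(\ref{it:open}), an orbit over
one piece has rotation number at most $3\kappa_n$. Each concatenation
costs at most $\kappa_n$. So every closed orbit over $\partial\Sigma_k$
satisfies $\rho(y)\leq8\kappa_nk+O(1)$, and Theorem~\ref{thm:iso} gives
$$
\tfrac12Na\,k\ \leq\ 4\kappa_n\,k+O(1).
$$
For large $k$, this contradicts the choice of $N$. The proof of
Theorem~\ref{thm:main} is complete. \qed

\section{Proof of the corollaries}

The first corollary uses a recent existence theorem for orbifold
rational curves.

\begin{fact}[{\cite[Prop.~3.2]{CT26}}]\label{fact:CT}
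Let $\mathcal T$ be the root stack of a projective manifold along a
simple normal crossing divisor, with finite orders. Let
$b:B\to\mathcal T$ be a morphism from a smooth projective curve, with
image not contained in the divisor, such that $\deg b^*K_{\mathcal T}<0$.
Then through the image of a general point of $B$ there is a morphism
$\bP^1\to\mathcal T$ with non-constant coarse map. \qed
\end{fact}

\begin{proof}[Proof of Corollary~\ref{cor:psef}]
Assume that $K_T+\Delta$ is not pseudo-effective, but that the variation
is maximal. Let $U\subset T^\circ$ be a dense open set on which the
moduli map is quasi-finite. By \cite{BDPP13} there is a curve
$B\subset T$ that meets $U$ and satisfies $(K_T+\Delta)\cdot B<0$. It
suffices to find a non-constant map $\nu:\bP^1\to T$ that meets $U$ and
has the following property at every point other than $0$ and $\infty$:
\begin{equation}\label{eq:contact}
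\text{the multiplicity of $\nu^*D_i$ is divisible by $m_i$, and is zero
if $m_i=\infty$.}
\end{equation}
Indeed, the local monodromy at such a point is a product of powers of
commuting monodromies around the $D_i$, with these multiplicities as
exponents, and is therefore trivial. By Theorem~\ref{thm:main} the
moduli map is constant along $\nu$, which is absurd.

If all $m_i$ are finite, a finite cover of $B$ lifts to the root stack
of $(T,\Delta)$, and Fact~\ref{fact:CT} provides $\nu$. In general, let
$D_\infty$ be the sum of the $D_i$ with $m_i=\infty$. By
\cite[Thm.~1.1]{CT26a}, if $(T',D')$ is a projective simple normal
crossing pair with $D'$ reduced, then through a general point of any
curve of negative $(K_{T'}+D')$-degree not contained in $D'$ there is a
rational curve whose normalization meets $D'$ at most once. We reduce to
this statement by a variant of the auxiliary construction used in
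\cite{CT26a}.

Let $\mathcal T$ be the root stack along the $D_i$ with finite $m_i$.
Let $\mathcal P\to\mathcal T$ be the fiber product of the bundles
$\bP(\sO\oplus\mathcal R_i)$, where the $\mathcal R_i$ are the root line
bundles. Let $\mathcal D$ be the union of their zero and infinity
sections with the preimage of $D_\infty$. Then
$K_{\mathcal P}+\mathcal D$ is the pull-back of $K_T+\Delta$. The
stabilizers act faithfully on $\bigoplus\mathcal R_i$, so
$\mathcal P\setminus\mathcal D$ is a smooth variety. Its fibers over
$T^\circ$ are tori. Let $(T',D')$ be a simple normal crossing
compactification of it that dominates the coarse space of $\mathcal P$.
The divisor $K_{T'}+D'$ is not pseudo-effective, because its
push-forward to that coarse space is the pull-back of $K_T+\Delta$. By
\cite{BDPP13} and the result just quoted, there is a non-constant map
$\bC\to\mathcal P\setminus\mathcal D$ that meets the preimage of $U$.
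Its projection to $T$ is non-constant, since tori contain no affine
lines, and it satisfies \eqref{eq:contact}. This proves the first
assertion.

Now assume that $\kappa(K_T+\Delta)=\dim T-1$. Let $T'\to T$ be a log
resolution on which the Iitaka fibration is a morphism. Let $\Delta'$ be
the strict transform of $\Delta$ plus the reduced exceptional divisor.
Since $(T,\Delta)$ is log canonical, $K_{T'}+\Delta'$ has the same
Iitaka fibration. It thus has degree zero on the general fiber, which is
a smooth curve transverse to the boundary. The orbifold structure of
Theorem~\ref{thm:main} on this curve is bounded by the restriction of
$\Delta'$. Hence the family is isotrivial on it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sc}]
The symplectic monodromy is trivial. By Theorem~\ref{thm:main}, the
moduli map is constant on every rational curve in $T$ that meets
$T^\circ$. Two general points of $T$ lie on such a curve.
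\end{proof}

\end{document}
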